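# Prime solutions of forms of degree $d$ in $12\cdot 2^d$ variables

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F$ be an integral form of degree $d$ in $n$ variables whose singular locus has dimension $\sigma$. We prove the Hardy–Littlewood asymptotic formula for prime solutions of $F=0$ when $n-\sigma\ge 12\cdot 2^d-20$. The best previous conditions had order $d^24^d$ in general and $d^42^d$ for nonsingular forms. For nonsingular systems of $R$ forms of degree $d$, we reduce the number of variables from $4^{d+2}d^2R^5$ to $R(R+1)(d-1)2^{d+1}+3R+2$.

## 1. Introduction

Let $F\in\mathbb Z[x_1,\dots,x_n]$ be a form of degree $d\ge2$. Put $V_F^*=\{x\in\mathbb C^n:\nabla F(x)=0\}$ and $\sigma=\dim V_F^*$. One expects $F=0$ to have many solutions in primes when $n-\sigma$ is large and the following local conditions hold.

**(⋆)** There is a nonsingular zero in $(0,1)^n$, and one in $(\mathbb Z_p^\times)^n$ for every prime $p$.

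### Previous results

Cook and Magyar [CM] proved this when $n-\sigma$ exceeds an exponential tower in $d$. Yamagishi [Y1] reduced the requirement to
$$n-\sigma\ge 2^83^45^2d^3(2d-1)^24^d,$$
and in [Y2] to a bound of order $d^34^d$. The best known conditions are as follows.

- Liu and Zhao [LZ], in the form recorded in [DY], require
$$n-\sigma\ge 12d(d-1)4^d+7(d-1)2^d+4d+8.$$
- For nonsingular forms with $d\ge4$, Diao and Yamagishi [DY] require
$$n\ge\big(24d^2(d-1)^2+7(d-1)\big)2^d+11.$$
- For nonsingular systems of $R$ forms of degree $d$, Liu and Zhao require $n\ge4^{d+2}d^2R^5$. Liu and Xie [LX] obtain the same bound for differing degrees.

For integer solutions, Birch's condition $n-\sigma>(d-1)2^d$ [B] was recently improved to $n-\sigma\ge2^{d+1}-3$ by Diao and Wurzinger [DW].

### New results

We set up the problem for a system $F=(F_1,\dots,F_R)$ of integral forms of degree $d$. Fix real functions $\omega_1,\dots,\omega_n$ of bounded variation on $[0,1]$, and put $\omega(x)=\prod_i\omega_i(x_i)$. Let $\lambda$ be either the von Mangoldt function or its restriction to the primes. Define
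$$\mathcal N(P)=\sum_{\substack{x\in\mathbb Z^n\cap[1,P]^n\\ F(x)=0}}\omega(x/P)\lambda(x_1)\cdots\lambda(x_n).$$
With $e(t)=e^{2\pi it}$, put
$$C(q,a)=\varphi(q)^{-n}\sum_{x\in((\mathbb Z/q\mathbb Z)^\times)^n}e\big(a\cdot F(x)/q\big),\qquad I(\tau)=\int_{[0,1]^n}\omega(x)e(\tau\cdot F(x))\,dx,$$
$$\mathfrak S=\sum_{q\ge1}\ \sum_{\substack{a\bmod q\\ \gcd(a_1,\dots,a_R,q)=1}}C(q,a),\qquad \mathfrak I=\int_{\mathbb R^R}I(\tau)\,d\tau .$$
We say that *the asymptotic formula holds* if $\mathfrak S$ and $\mathfrak I$ converge absolutely and, for all such $\omega,\lambda$ and all $A>0$,
$$\mathcal N(P)=\mathfrak S\,\mathfrak I\,P^{n-Rd}+O\big(P^{n-Rd}(\log P)^{-A}\big).\tag{1}$$

**Theorem 1.** *Let $F$ be a single form of degree $d\ge2$ with*
$$n-\dim V_F^*\ge 12\cdot2^d-20 .$$
*Then the asymptotic formula holds. If (⋆) holds and $\omega=1$, then $\mathfrak S\mathfrak I>0$. For $d=3,4,5$, it suffices that $n-\dim V_F^*\ge d\,2^{d+1}+4$.*

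| $d$ | 3 | 4 | 5 | 6 |
|---|---|---|---|---|
| Best previous bound, nonsingular $F$ | 4740 | 37224 | 246684 | 1384651 |
| Theorem 1, all $F$ | 52 | 132 | 324 | 748 |

Theorem 1 improves the known results for every $d\ge3$. Its bound is less than six times the bound of [DW] for integer solutions, and it is below Birch's bound when $d\ge13$. For nonsingular quadratic forms, stronger results are already known [Z, G].

**Theorem 2.** *Let $F_1,\dots,F_R$ be forms of degree $d\ge2$, and put $\sigma=\max_{b\in\mathbb C^R\setminus\{0\}}\dim V^*_{b\cdot F}$. If*
$$n-2\sigma>R(R+1)(d-1)2^{d+1}+R+3,$$
*then the asymptotic formula holds. If (⋆) holds and $\omega=1$, then $\mathfrak S\mathfrak I>0$. For a nonsingular system, it suffices that*
$$n\ge R(R+1)(d-1)2^{d+1}+3R+2 .$$

Here a system is nonsingular if its Jacobian has rank $R$ at every nonzero complex zero.

### Method and credit

We split the variables into two large blocks $y,z$ and regard $e(\alpha F(y,z))$ as the kernel of an operator $K_\alpha$. The Cotlar–Stein lemma bounds the $L^1$ norm of the exponential sum over primes in terms of $\|K_\alpha^*K_\beta\|$ and $\|K_\alpha K_\beta^*\|$. These norms are controlled by exponential sums with two frequencies and no prime weights. The bound obtained is already correct up to logarithms, so only a logarithmic saving is needed from the primes.

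This reduction and the two-frequency estimate (Proposition 11) are the main new ingredients. The use of correlations between two frequencies, together with a small saving from a few variables, goes back to Liu and Zhao [LZ]. Green [G] used an operator viewpoint for quadratic forms.

To prove Proposition 11 we adapt the method of Diao and Wurzinger [DW]. The dilated van der Corput differencing, the choice of moduli and the one-frequency second moment argument are theirs, and build on [BHB, BP]. We prove the versions that we need.

**Notation.** Throughout, $P$ is large, $L=\log P$, $\mathbb T=\mathbb R/\mathbb Z$, and $|x|$ is the maximum norm. For real $t$, $\|t\|$ is the distance to $\mathbb Z$. The symbol $\mathbb E$ denotes an average. Implied constants may depend on $F$, on fixed weights, and on exponents such as $A,B,\varepsilon$. Put
$$\mathfrak M_R(Q)=\{\alpha\in\mathbb T^R:\ |\alpha-a/q|\le QP^{-d}\text{ for some }1\le q\le Q,\ a\in\mathbb Z^R\}.$$

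## 2. Reduction to almost orthogonality

In this section $R$ is arbitrary. Fix $\psi:\mathbb R\to[0,1]$ that equals $1$ on $(0,1]$ and vanishes outside $[-2,2]$. For a vector $y$, write $\psi(y)=\prod_i\psi(y_i)$. For a set $J$ of indices, let $\mu_J$ be the measure on $\mathbb Z^J$ with mass $P^{-|J|}\psi(y/P)$ at $y$.

A *splitting* is a partition $\{1,\dots,n\}=Y\sqcup Z\sqcup W$. We write $x=(y,z,w)$ accordingly. A splitting is *adapted* to a monomial of degree $d$ in either of two cases:

- **(a)** the monomial is $x_i^d$, and $W=\{i\}$;
- **(b)** the monomial involves variables from both $Y$ and $Z$, and $W=\varnothing$.

Define $\Gamma_Y(\alpha,\beta)\ge0$ by
$$\Gamma_Y(\alpha,\beta)^2=\max_{w,w'}\iint\Big|\int e\big(\alpha\cdot F(y,z,w)-\beta\cdot F(y,z',w')\big)\,d\mu_Y(y)\Big|^2d\mu_Z(z)\,d\mu_Z(z'),\tag{2}$$
where $w,w'$ run over the integer points of $[1,P]^W$. Define $\Gamma_Z$ by exchanging the roles of $Y$ and $Z$. Both functions are $O(1)$.

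Call the splitting *good* if there are constants $0<\eta<1/2$ and $C$ with the following property. For all large $P$, the torus $\mathbb T^R$ has a partition into at most $L^C$ measurable sets $E$, each satisfying
$$\sup_{\alpha\in E}\int_E\big(\Gamma_Y(\alpha,\beta)^\eta+\Gamma_Z(\alpha,\beta)^\eta\big)\,d\beta\le P^{-Rd}L^C.\tag{3}$$

**Proposition 3.** *Suppose that there are $R$ monomials whose coefficient vectors in $F$ are linearly independent, and that each has a good adapted splitting. Then the asymptotic formula holds. Moreover $\mathfrak S\mathfrak I>0$ if (⋆) holds and $\omega=1$.*

Put $\lambda_i(t)=\omega_i(t/P)\lambda(t)$ for integers $1\le t\le P$, and $\lambda_i(t)=0$ otherwise. Let $\lambda_J$ be the product of these weights over $J$, and put
$$S(\alpha)=\sum_x\lambda_1(x_1)\cdots\lambda_n(x_n)e(\alpha\cdot F(x)).$$
Then $\mathcal N(P)=\int_{\mathbb T^R}S(\alpha)\,d\alpha$. We need two known lemmas.

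**Lemma 4.** *For every $A>0$ and $m\ge1$ there is $B$ such that the following bounds hold uniformly for $\xi\notin\mathfrak M_1(L^B)$.*

1. *If $g\in\mathbb R[t]$ has leading term $\xi t^d$, then $\sum_t\lambda_i(t)e(g(t))\ll PL^{-A}$.*
2. *If $g\in\mathbb R[x_1,\dots,x_m]$ has degree $d$, and $\xi$ is the coefficient of a monomial of degree $d$, then $\sum_{|x|\le2P}e(g(x))\ll P^mL^{-A}$.*

*Proof.* Dirichlet's theorem gives a reduced fraction $a/q$ with
$$L^B<q\le P^dL^{-B},\qquad|\xi-a/q|\le\min(q^{-2},P^{-d}).$$
Under these conditions, part 2 is the multidimensional Weyl inequality with logarithmic loss [MST, Theorem 3.1].

For part 1 we use the Vinogradov–Hua estimate [H, Theorem 10]. It states that for each $A'$ there is $B'$ such that
$$\sum_{p\le X}e\big(ap^d/q+g_0(p)\big)\ll X(\log X)^{-A'}$$
whenever $(a,q)=1$ and $(\log X)^{B'}<q\le X^d(\log X)^{-B'}$, uniformly in real polynomials $g_0$ of degree less than $d$. For large $B$ this applies to all $X\in[PL^{-A'},P]$, and smaller $X$ are treated trivially. The function $\omega_i(t/P)(\log t)e((\xi-a/q)t^d)$ has size and total variation $O(L)$ on $[1,P]$, and proper prime powers are negligible. Partial summation finishes the proof. ∎

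**Lemma 5** (Cotlar–Stein; see [S, Chapter VII]). *Let $K_\alpha$, $\alpha\in E\subseteq\mathbb T^R$, be a bounded measurable family of operators between finite-dimensional Hilbert spaces. Suppose that for all $\alpha\in E$,*
$$\int_E\|K_\alpha^*K_\beta\|^{1/2}d\beta\le M,\qquad\int_E\|K_\alpha K_\beta^*\|^{1/2}d\beta\le M.$$
*Then $\int_E|\langle K_\alpha u,v\rangle|\,d\alpha\le M\|u\|\|v\|$ for all $u,v$.*

*Proof.* Multiplying each $K_\alpha$ by a scalar of modulus one, we may assume that $\langle K_\alpha u,v\rangle\ge0$. Put $T=\int_EK_\alpha\,d\alpha$ and expand $(T^*T)^m$. Bound each product of $2m$ operators by pairing adjacent factors in the two possible ways, and take the geometric mean of the two bounds. Integration gives
$$\|T\|^{2m}\le M^{2m-1}\sup_\alpha\|K_\alpha\|.$$
Letting $m\to\infty$ gives $\|T\|\le M$. ∎

### Proof of Proposition 3

**Minor arcs.** Take one of the $R$ monomials. Let $v\in\mathbb Z^R$ be its coefficient vector, and fix a good adapted splitting. Let $K_\alpha:L^2(\mu_Z)\to L^2(\mu_Y)$ be the integral operator with kernel
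$$P^{-|W|}\sum_w\lambda_W(w)e(\alpha\cdot F(y,z,w)).$$
If $W=\varnothing$, the kernel is $e(\alpha\cdot F(y,z))$. Then
$$S(\alpha)=P^n\langle K_\alpha\lambda_Z,\lambda_Y\rangle,\qquad\|\lambda_Y\|\|\lambda_Z\|\ll L^n.$$
Use the triangle inequality in $w,w'$, and bound operator norms by Hilbert–Schmidt norms. This gives
$$\|K_\alpha^*K_\beta\|\ll L^2\Gamma_Y(\alpha,\beta),\qquad\|K_\alpha K_\beta^*\|\ll L^2\Gamma_Z(\alpha,\beta).\tag{4}$$

Put $\mathfrak n=\{\alpha:v\cdot\alpha\notin\mathfrak M_1(L^B)\}$. We claim that, if $B$ is large in terms of $A$, then
$$\|K_\alpha\|\ll L^{-A}\qquad(\alpha\in\mathfrak n).\tag{5}$$
In case (a), Lemma 4(1) bounds the kernel pointwise. In case (b), replacing $\psi$ by $1_{[-2,2]}$ does not decrease the operator norm. The inequality $\|K\|^4\le\operatorname{tr}((K^*K)^2)$ therefore gives
$$\|K_\alpha\|^4\le P^{-2n}\sum_{|y|,|y'|,|z|,|z'|\le2P}e\big(\alpha\cdot(F(y,z)-F(y',z)-F(y,z')+F(y',z'))\big).$$
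The chosen monomial in $(y,z)$ has coefficient $v\cdot\alpha$ in this phase, so Lemma 4(2) proves (5).

For $\alpha,\beta\in\mathfrak n$, (4) and (5) imply
$$\|K_\alpha^*K_\beta\|^{1/2}\ll L^{1-A(1-2\eta)}\Gamma_Y(\alpha,\beta)^\eta,$$
and similarly for $K_\alpha K_\beta^*$. Apply Lemma 5 on each set $E\cap\mathfrak n$, use (3), and sum over $E$. We obtain
$$\int_{\mathfrak n}|S(\alpha)|\,d\alpha\ll P^{n-Rd}L^{n+2C+1-A(1-2\eta)}.$$

If $v\cdot\alpha\in\mathfrak M_1(L^B)$ for all $R$ coefficient vectors $v$, then Cramer's rule gives $\alpha\in\mathfrak M_R(L^{RB+1})$. Since $\eta<1/2$, it follows that for every $A$ there is $B(A)>0$ such that
$$\int_{\mathbb T^R\setminus\mathfrak M_R(L^B)}|S(\alpha)|\,d\alpha\ll P^{n-Rd}L^{-A}\qquad(B\ge B(A)).\tag{6}$$

**Major arcs.** Fix $B$. Apply the Siegel–Walfisz theorem and partial summation in each variable. For some $\delta>0$ this gives
$$S(a/q+\tau P^{-d})=P^n\big(C(q,a)I(\tau)+O(e^{-\delta\sqrt L})\big)\qquad(q,|\tau|\le2L^B).\tag{7}$$
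The arcs around distinct reduced fractions are disjoint.

Convergence of $\mathfrak S$ and $\mathfrak I$ follows from the minor arc bound, by a device also used in [DW]. Put
$$\Phi(Q)=\sum_{q\le Q}\sum_a|C(q,a)|\int_{|\tau|\le Q}|I(\tau)|\,d\tau,$$
where $a$ runs over the same residues as in $\mathfrak S$. Given large $Q$, choose $P$ with $L^{B(1)}=Q$. Integrate the absolute value of (7) over $\mathfrak M_R(2Q)\setminus\mathfrak M_R(Q)$, and compare with (6) for $A=1$. This gives $\Phi(2Q)-\Phi(Q)\ll Q^{-1/B(1)}$. Hence $\Phi(\infty)$ is finite, and
$$\Phi(\infty)-\Phi(Q)\ll Q^{-1/B(1)}.\tag{8}$$
The term $q=1$ shows that $I\in L^1$. Taking $\omega=1$, so that $I(0)=1$, shows that $\mathfrak S$ converges absolutely. Formula (1) now follows from (6), (7) and (8) on taking $B$ large.

**Positivity.** By absolute convergence and the Chinese remainder theorem,
$$\mathfrak S=\prod_p\lim_{k\to\infty}\frac{p^{kR}}{\varphi(p^k)^n}\#\{x\in((\mathbb Z/p^k\mathbb Z)^\times)^n:F(x)\equiv0\bmod p^k\}.$$
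Under (⋆), Hensel's lemma shows that every factor is positive, so $\mathfrak S>0$. Since $I\in L^1$, Fourier inversion gives
$$\mathfrak I=\lim_{\varepsilon\to0}(2\varepsilon)^{-R}\int_{\{x\in[0,1]^n:\,|F(x)|\le\varepsilon\}}\omega(x)\,dx .$$
For $\omega=1$ this is positive by (⋆) and the implicit function theorem. ∎

## 3. Three lemmas on forms

We work over $\overline{\mathbb Q}$, or over $\overline{\mathbb F}_p$ with $p>d$. For a form $G$ of degree at least $2$ in $N$ variables, possibly the zero form, and a set $J$ of indices, put
$$r_J(G)=\operatorname{codim}\{x:\partial_jG(x)=0\text{ for all }j\in J\},\qquad r(G)=r_{\{1,\dots,N\}}(G).$$
For a linear form $G$, put $r(G)=N$ if $G\ne0$, and $r(G)=0$ otherwise.

Every irreducible component of a cone contains the origin. Thus cones $V,V'$ satisfy
$$\operatorname{codim}(V\cap V')\le\operatorname{codim}V+\operatorname{codim}V'.\tag{9}$$

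**Lemma 6.** *Let $c\ge1$ be an integer, and let $F$ be a form with $n-\dim V_F^*\ge2c+2$. Some monomial occurring in $F$ has an adapted splitting for which $f=F|_{w=0}$ satisfies $r_Y(f),r_Z(f)\ge c$.*

*Proof.* By (9), the function $J\mapsto r_J(f)$ is subadditive, and it increases by $0$ or $1$ when an index is added. So if $r(f)\ge2c'$ for an integer $c'$, we can choose $Y$ with $r_Y(f)=c'$, and its complement $Z$ then has $r_Z(f)\ge c'$.

Suppose that some $x_i^d$ occurs in $F$, and take $W=\{i\}$. Regard $V_f^*$ as a subset of the hyperplane $x_i=0$. Then $V_f^*\cap\{\partial_iF=0\}\subseteq V_F^*$, so $\dim V_f^*\le\dim V_F^*+1$. Thus $r(f)\ge2c$, and we take $c'=c$.

Otherwise take $W=\varnothing$ and $c'=c+1$. Choose any monomial of $F$. It involves at least two variables. If they all lie in one block, move one of them to the other block. This lowers $r_Y$ or $r_Z$ by at most one. ∎

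The next lemma extends an argument of [BHB] to directions supported on a subset of the coordinates.

**Lemma 7.** *Let $G$ be a form of degree $j$, where $2\le j\le d$, and let $H\ge1$. In characteristic $p$, assume also that $p>2H$. Then*
$$\mathop{\mathbb E}_{h\in\mathbb Z^J,\ |h|\le H}H^{-r(h\cdot\nabla G)}\ll_{N,d}H^{-r_J(G)}.$$

*Proof.* Let $M(x)=(\partial_i\partial_lG(x))_{i\in J,\,1\le l\le N}$, and consider
$$\mathcal X=\{(h,x):h^{\mathsf T}M(x)=0\}\subseteq\mathbb A^J\times\mathbb A^N,\qquad\mathcal X'=\{(v,x):M(x)v=0\}\subseteq\mathbb A^{2N}.$$
Stratifying by the rank of $M(x)$ shows that these sets have the same codimension. By Euler's identity, the cone $\mathcal X'$ meets the diagonal $v=x$ in a set of dimension $N-r_J(G)$. Hence (9) gives $\operatorname{codim}\mathcal X\ge r_J(G)$.

For $0\le s<N$, put $\mathcal B_s=\{h\in\mathbb A^J:r(h\cdot\nabla G)\le s\}$. The fibres of $\mathcal X$ over $\mathcal B_s$ have dimension at least $N-s$. Thus $\operatorname{codim}\mathcal B_s\ge r_J(G)-s$.

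The set $\mathcal B_s$ is defined by equations of degree $O_{N,d}(1)$. For $j=2$ it is a linear space. For $j\ge3$, it is the set of $h$ for which the cone $\{\nabla(h\cdot\nabla G)=0\}$ meets every $(s+1)$-dimensional subspace nontrivially, and resultants express this by equations of bounded degree.

We now use the standard Schwartz–Zippel bound: an algebraic set of dimension $m$, defined by equations of bounded degree, contains $O(|\mathcal A|^m)$ points with all coordinates in a given finite set $\mathcal A$. The proportion of our vectors $h$ lying in $\mathcal B_s$ is therefore $O(H^{s-r_J(G)})$. Multiply by $H^{-s}$ and sum over $s<N$. The remaining vectors contribute at most $H^{-N}$. ∎

Call a smooth complex weight *admissible* if it is supported in a box of side $O(1)$ and its derivatives of each fixed order are $O(1)$. The next lemma is [DW, Lemma 2.3] with a real linear phase added.

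**Lemma 8.** *Let $p\ge P$ be prime, and let $2\le j\le d$. Let $g\in\mathbb Z[x_1,\dots,x_N]$ have degree at most $j$, with degree-$j$ part $G$. Put $r=r(G)$, computed over $\overline{\mathbb F}_p$. For admissible $\chi$ and all $\xi\in\mathbb R^N$,*
$$P^{-N}\sum_{x\in\mathbb Z^N}\chi(x/P)e\big(g(x)/p+\xi\cdot x\big)\ll(\sqrt p/P)^r .$$

*Proof.* We may assume $r\ge1$. A general linear space $\mathbb P^{r-1}\subseteq\mathbb P^{N-1}$ misses the singular locus of $G=0$. By Bertini's theorem, $G(Mv)$ is therefore a nonsingular form in $v$ for a general $N\times r$ matrix $M$.

The resultant of the partial derivatives of $G(Mv)$ is thus a nonzero polynomial in $M$ modulo $p$, of bounded degree. As $p$ is large, it is nonzero at an integer matrix $M$ with entries $O(1)$. This matrix has rank $r$. Complete it to a nonsingular square matrix by standard basis vectors. The columns then span a lattice of index $O(1)$.

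Our sum now splits into $O(P^{N-r})$ sums of the shape
$$\sum_{v\in\mathbb Z^r}\chi_1(v/P)e\big(g_1(v)/p+\xi_1\cdot v\big),$$
where $\chi_1$ is admissible and $g_1$ has leading form $G(Mv)$. Since this form is nonsingular modulo $p$ and $p\nmid j$, Deligne's theorem [De, Théorème 8.4] gives
$$\Big|\sum_{v\bmod p}e\big((g_1(v)+m\cdot v)/p\big)\Big|\le(j-1)^rp^{r/2}\qquad(m\in\mathbb Z^r).$$
By Poisson summation and $p\ge P$, each of the sums is
$$\ll(P/p)^rp^{r/2}\sum_{m\in\mathbb Z^r}\big|\widehat{\chi_1}\big(P(m/p-\xi_1)\big)\big|\ll p^{r/2}.\qquad∎$$

## 4. Differencing with two frequencies

In Sections 4 and 5 we take $R=1$ and choose $\psi$ smooth. Fix a splitting, and put $f=F|_{w=0}$ and $N=|Y|+|Z|$. Assume that $r_Y(f)\ge c$ over $\overline{\mathbb Q}$. The same then holds over $\overline{\mathbb F}_p$ for all large $p$. From now on write
$$x=(y,z),\qquad\gamma=\alpha-\beta .$$

In (2), fix $w,w'$ and substitute $z'=z+u$, where $|u|\le4P$. The phase becomes
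$$\phi(x)=\gamma g_1(x)+\alpha g_2(x),\qquad g_1=F(y,z+u,w'),\quad g_2=F(y,z,w)-g_1 .\tag{10}$$
The polynomials $g_1,g_2$ have integer coefficients. The degree-$d$ part of $g_1$ is $f$, and $\deg g_2<d$. The polynomials $P^{-d}g_i(Px)$ have coefficients $O(1)$.

We use van der Corput's inequality with dilated shifts. Let $\Psi:\mathbb Z^m\to\mathbb C$ be supported on $|x|\le2P$, let $H\ge1$, and let $t\le P/H$ be a positive integer. Then
$$\Big|P^{-m}\sum_x\Psi(x)\Big|^2\ll\sum_{|h|\le H}\rho(h)\,P^{-m}\sum_x\Psi(x+th)\overline{\Psi(x)},\tag{11}$$
where $0\le\rho(h)\le H^{-m}$ and $\rho$ does not depend on $\Psi$. To see this, replace $\Psi(x)$ by the average of $\Psi(x+tv)$ over integer vectors $v\in[0,H]^m$, and apply Cauchy–Schwarz in $x$.

Let $H\ge1$ and $H_i=H^{2^i}$. Fix $1\le k\le d-1$ and positive integers $t_i\le P/H_i$ for $i\le k$. Put $T=t_1\cdots t_k$ and $\Delta_h\phi(x)=\phi(x+h)-\phi(x)$.

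Apply (11) with parameters $t_1,H_1$ to the sum over $y$ in (2). Then sum over $z$ with $u$ fixed, *before* taking absolute values. This gives
$$\Gamma_Y(\alpha,\beta)^2\ll\max_{u,w,w'}\ \mathop{\mathbb E}_{h_1\in\mathbb Z^Y,\ |h_1|\le H_1}|\Sigma_1|.\tag{12}$$
Here, and for later indices,
$$\Sigma_i=P^{-N}\sum_{x\in\mathbb Z^N}\chi_i(x/P)\,e\big(\Delta_{t_ih_i}\cdots\Delta_{t_1h_1}\phi(x)\big),$$
with weights
$$\chi_1(y,z)=\psi(y)\psi(y+t_1h_1/P)\psi(z)\psi(z+u/P),\qquad\chi_i(x)=\chi_{i-1}(x)\chi_{i-1}(x+t_ih_i/P).$$
These weights are admissible, uniformly in all parameters. The later differences are taken in all $N$ variables, and (11) gives
$$|\Sigma_{i-1}|^2\ll\mathop{\mathbb E}_{h_i\in\mathbb Z^N,\ |h_i|\le H_i}|\Sigma_i|\qquad(2\le i\le k).\tag{13}$$
Put $f_i=(h_i\cdot\nabla)\cdots(h_1\cdot\nabla)f$.

**Lemma 9.** *Compute $r$ either over $\overline{\mathbb Q}$, or over $\overline{\mathbb F}_p$ for a large prime $p>2H_k$. If $\Sigma_k\ll H_k^{-r(f_k)}$ uniformly in $u,w,w',h_1,\dots,h_k$, then $\Gamma_Y(\alpha,\beta)\ll H^{-c}$.*

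*Proof.* Suppose that $\Sigma_i\ll H_i^{-r(f_i)}$ for some $i\ge2$. By (13) and Lemma 7, $|\Sigma_{i-1}|^2\ll H_i^{-r(f_{i-1})}$. Since $H_i=H_{i-1}^2$, this is the same statement with index $i-1$. Hence $\Sigma_1\ll H_1^{-r(f_1)}$. Now (12) and Lemma 7 with $J=Y$ give $\Gamma_Y^2\ll H_1^{-c}=H^{-2c}$. ∎

**Lemma 10.** *Suppose that $k\le d-2$ and $H_k\le P^{1/2}$. Put $X=(P/H_k)^2$, let $p\in(X,2X]$ be prime, and put $q=pT$. Suppose that for some integers $a,b$,*
$$\gamma=b/q+O(P^{-d}),\qquad p\nmid b,\qquad\alpha=a/q+O(P^{-d}).$$
*Then $\Gamma_Y(\alpha,\beta)\ll H^{-c}$. If $k=d-2$, the hypothesis on $\alpha$ may be omitted.*

*Proof.* By (10), $\phi(x)$ equals $(bg_1+ag_2)(x)/q$ plus a polynomial in $x/P$ with bounded coefficients. The differences of the second polynomial can be absorbed into the admissible weight.

If $g$ is an integer polynomial, then so is $t^{-1}\Delta_{th}g$. Therefore
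$$\Delta_{t_kh_k}\cdots\Delta_{t_1h_1}(bg_1+ag_2)=Tg,$$
where $g\in\mathbb Z[x]$ has degree at most $d-k$, with degree-$(d-k)$ part $bf_k$. The remaining phase in $\Sigma_k$ is $g/p$. Since $p>X\ge P$ and $p\nmid b$, Lemma 8 gives
$$\Sigma_k\ll(\sqrt p/P)^{r(f_k)}\ll H_k^{-r(f_k)}.$$
Now apply Lemma 9 over $\overline{\mathbb F}_p$.

If $k=d-2$, the differences of $\alpha g_2$ have degree at most one. Lemma 8 allows an arbitrary real linear phase, so no approximation to $\alpha$ is needed. ∎

## 5. Proof of Theorem 1

Put
$$D=2^d-2,\qquad\Theta=\begin{cases}d\,2^{d-1}&\text{if }d=3,4,5,\\3D&\text{otherwise.}\end{cases}$$
Then $\Theta\ge2D$. We must prove Theorem 1 under the hypothesis $n-\dim V_F^*\ge4\Theta+4$.

**Proposition 11.** *There is a constant $C_0$ with the following property. For every $H\ge1$ there is a measurable set $\mathcal E(H)\subseteq\mathbb T$ of measure $O(H^{\Theta+1/4}P^{-d})$ such that, for all $\alpha\notin\mathcal E(H)$,*
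$$\operatorname{meas}\{\beta\in\mathbb T:\Gamma_Y(\alpha,\beta)>C_0H^{-c}\}\ll H^{\Theta+1/4}P^{-d}.$$

*Proof.* For $H>P^{d/\Theta}$ we take $\mathcal E(H)=\mathbb T$. Two ranges remain.

**Range 1: $H\le P^{2/(3D)}$.** Here we cannot afford to lose a factor $P^\varepsilon$. Take $\mathcal E(H)=\varnothing$ and $k=d-1$, so that $H_1\cdots H_k=H^D$.

By (10), the phase of $\Sigma_k$ is $\gamma Tf_k(x)$ plus a constant. The linear form $f_k$ has integer coefficients of size at most $M=C_1H^D$, where $C_1\ge2$ depends only on $f$. Put $\delta=H^{1/8}/P$. Then $3M\delta<1$ for large $P$.

Let $\ell=\sum_{i\le k}\lfloor\log_2(P/H_i)\rfloor$, so that $2^\ell\gg P^{d-1}H^{-D}$. Every $T=2^l$ with $0\le l\le\ell$ is a product of permitted values $t_i$. Suppose that for some such $l$,
$$\|2^lm\gamma\|>\delta\qquad\text{for all integers }1\le m\le M.\tag{14}$$
With this choice of $T$, Poisson summation gives $\Sigma_k\ll_A(P\delta)^{-A}$ whenever $f_k\ne0$. Taking $A$ large, we get $\Sigma_k\ll H_k^{-r(f_k)}$, and this is trivial when $f_k=0$. Lemma 9 over $\overline{\mathbb Q}$ yields $\Gamma_Y\ll H^{-c}$.

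It remains to bound the measure of those $\gamma$ for which (14) fails for every $l$. For such $\gamma$ there are integers $a_l$ and $1\le m_l\le M$ with
$$|2^lm_l\gamma-a_l|\le\delta\qquad(0\le l\le\ell).$$
It follows that $|a_{l+1}m_l-2a_lm_{l+1}|\le3M\delta<1$. Hence $a_l/m_l=2^la_0/m_0$ for all $l$.

Write $a_0/m_0=a/q$ in lowest terms, and let $q'$ be the odd part of $q$. Then $q\le M$ and $q'\mid m_\ell$, so
$$|\gamma-a/q|\le\delta2^{-\ell}/q'.$$
The measure of these $\gamma$ is therefore
$$\ll\delta2^{-\ell}\sum_{q\le M}\frac q{q'}\ll\delta2^{-\ell}M\log M\ll H^{2D+1/4}P^{-d}.$$

**Range 2: $P^{2/(3D)}<H\le P^{d/\Theta}$.** This range is empty for $d=2$, so assume $d\ge3$. Then $H\le P^{1/4}$. Let $k$ be the largest integer in $[1,d-2]$ with $H_k\le P^{1/2}$, and put $X=(P/H_k)^2$.

*The moduli.* Let $\mathcal Q$ be the set of integers $q=pt_1\cdots t_k$ with $p\in(X,2X]$ prime and $P/(2H_i)<t_i\le P/H_i$. Since $t_i<p$, each $q\in\mathcal Q$ determines $p$ and $T=q/p$.

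Put $U_i=P^{i+2}H^{-(2^{i+2}-2)}$. Every $q\in\mathcal Q$ satisfies $q\asymp U_k$. The prime number theorem and the divisor bound give $|\mathcal Q|\gg U_kP^{-\varepsilon}$. For $k<i\le d-2$ we have $U_i/U_{i-1}=P/H_i^2<1$, so $U_k\ge U_{d-2}=P^dH^{-D}$. With $\delta=U_kP^{-d}$, we thus have
$$H^{-D}\le\delta\le\tfrac12,\qquad|\mathcal Q|\gg\delta P^{d-\varepsilon}.\tag{15}$$
If $q\in\mathcal Q$ and $\|q\xi\|\le\delta$, then $\xi$ lies within $O(P^{-d})$ of a fraction with denominator $q$.

*A variance bound.* Let $0\le n_m\le V$ be weights supported on $1\le m\le P^{O(1)}$, and let $P^{-O(1)}\le\vartheta\le1/2$. The function
$$\nu(\xi)=\sum_mn_m1_{\|m\xi\|\le\vartheta}$$
has mean $2\vartheta\sum_m n_m$ on $\mathbb T$. We claim that
$$\operatorname{Var}\nu\ll P^\varepsilon V\vartheta\sum_mn_m.\tag{16}$$
Indeed, for $l\neq0$ the $l$-th Fourier coefficient of $1_{\|\xi\|\le\vartheta}$ is $O(\min(\vartheta,1/|l|))$. By Parseval's identity, the covariance of the indicators with indices $m'\le m$ is
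$$\ll\sum_{l\ge1}\min(\vartheta,1/l)\frac{\gcd(m,m')}{lm}\ll\vartheta L\,\frac{\gcd(m,m')}m .$$
Since $\sum_{m'\le m}\gcd(m,m')\ll m^{1+\varepsilon}$, this proves (16).

*The first frequency.* Suppose first that $d\ge6$. Put
$$\mathcal Q_\alpha=\{q\in\mathcal Q:\|q\alpha\|\le\delta\},\qquad\mathcal E(H)=\{\alpha:|\mathcal Q_\alpha|<\delta|\mathcal Q|\}.$$
The mean of $|\mathcal Q_\alpha|$ is $2\delta|\mathcal Q|$. Chebyshev's inequality, (15) and (16) give
$$\operatorname{meas}\mathcal E(H)\ll\frac{P^\varepsilon}{\delta|\mathcal Q|}\ll H^{2D}P^{-d+2\varepsilon}.\tag{17}$$

If $d=3,4,5$, then $H\le P^{1/2^{d-1}}$, so $k=d-2$ and Lemma 10 places no condition on $\alpha$. In this case put $\mathcal Q_\alpha=\mathcal Q$ and $\mathcal E(H)=\varnothing$.

In both cases, (15) shows that
$$\delta|\mathcal Q_\alpha|\gg H^{-\Theta}P^{d-\varepsilon}\qquad(\alpha\notin\mathcal E(H)).\tag{18}$$

*The second frequency.* Fix $\alpha\notin\mathcal E(H)$, and define
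$$\nu_1(\gamma)=\sum_{q\in\mathcal Q_\alpha}1_{\|q\gamma\|\le\delta},\qquad\nu_2(\gamma)=\sum_{q=pT\in\mathcal Q_\alpha}1_{\|T\gamma\|\le\delta/X}.$$
If $|q\gamma-b|\le\delta$ and $p\mid b$, then $\|T\gamma\|\le\delta/X$. So whenever $\nu_1(\gamma)>\nu_2(\gamma)$, some $q\in\mathcal Q_\alpha$ satisfies the hypotheses of Lemma 10, and $\Gamma_Y(\alpha,\alpha-\gamma)\ll H^{-c}$.

The mean of $\nu_1-\nu_2$ is $2\delta|\mathcal Q_\alpha|(1-1/X)\ge\delta|\mathcal Q_\alpha|$. Each $T$ occurs at most $X$ times in $\nu_2$. Apply (16) to $\nu_1$ with $(V,\vartheta)=(1,\delta)$, and to $\nu_2$ with $(V,\vartheta)=(X,\delta/X)$. Both variances are $O(P^\varepsilon\delta|\mathcal Q_\alpha|)$. By Chebyshev's inequality and (18),
$$\operatorname{meas}\{\gamma:\nu_1(\gamma)\le\nu_2(\gamma)\}\ll\frac{P^\varepsilon}{\delta|\mathcal Q_\alpha|}\ll H^\Theta P^{-d+2\varepsilon}.\tag{19}$$
In this range $P^{2\varepsilon}\le H^{1/4}$ for small fixed $\varepsilon$. Thus (17) and (19) complete the proof. ∎

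**Proof of Theorem 1.** Put $c=2\Theta+1$, so that $n-\dim V_F^*\ge2c+2$. Take the splitting given by Lemma 6. By Proposition 3, it suffices to show that this splitting is good.

Since $c/2=\Theta+1/2$, we can choose $\eta<1/2$ with $c\eta>\Theta+1/4$. Enlarge $C_0$ so that $\Gamma_Y\le C_0$ everywhere. The sets
$$E_i=\mathcal E(2^i)\setminus\bigcup_{0\le l<i}\mathcal E(2^l)\qquad(i\ge0)$$
partition $\mathbb T$. Only $O(L)$ of them are nonempty, and $E_0=\varnothing$.

Let $\alpha\in E_i$. For $1\le l<i$, Proposition 11 shows that the set of $\beta$ with
$$C_02^{-lc}<\Gamma_Y(\alpha,\beta)\le C_02^{-(l-1)c}$$
has measure $O(2^{l(\Theta+1/4)}P^{-d})$. On the rest of $E_i$ we have $\Gamma_Y\le C_02^{-(i-1)c}$, and $E_i$ itself has measure $O(2^{i(\Theta+1/4)}P^{-d})$. Therefore
$$\int_{E_i}\Gamma_Y(\alpha,\beta)^\eta\,d\beta\ll P^{-d}\sum_{l=1}^i2^{l(\Theta+1/4-c\eta)}\ll P^{-d}.$$
The same argument applies to $\Gamma_Z$, because $r_Z(f)\ge c$. The common refinement of the two partitions satisfies (3). ∎

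## 6. Proof of Theorem 2

We use Birch's Weyl estimate [B], in the form with logarithmic losses proved in [LZ, Section 3].

**Lemma 12.** *Let $G=(G_1,\dots,G_R)$ be integral forms of degree $d$ in $m$ variables. Suppose that the locus where their Jacobian has rank less than $R$ has codimension at least $\kappa>0$. Let $1\le Q\le\frac14P^{Rd/(R+1)}$. Then either $|q\gamma-a|\le QP^{-d}$ for some $1\le q\le Q$ and $a\in\mathbb Z^R$, or*
$$\sum_{x\in\mathbb Z^m\cap[1,P]^m}e\big(\gamma\cdot G(x)+g(x)\big)\ll P^mL^mQ^{-\kappa/(2^{d-1}(d-1)R)}$$
*uniformly in real polynomials $g$ of degree less than $d$.*

The set of $\gamma\in\mathbb T^R$ satisfying the first alternative has measure $O(Q^{R+1}P^{-Rd})$.

Take $\psi=1_{(0,1]}$. Since $\sigma<n$, the forms $F_i$ are linearly independent, so there are $R$ monomials with independent coefficient vectors. Each has an adapted splitting in which $|Y|$ and $|Z|$ differ by at most one. We show that every such splitting is good.

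Put $s=|W|\le1$, $f=F|_{w=0}$, and
$$G(y,y',z)=f(y,z)-f(y',z).$$

**The singular locus of $G$.** Fix $b\in\mathbb C^R\setminus\{0\}$ and put $g=b\cdot f$. As in Lemma 6, $\dim V_g^*\le\sigma+s$. A singular point of $b\cdot G$ satisfies
$$\nabla_yg(y,z)=0,\qquad\nabla g(y',z)=\nabla g(y,z).$$
By (9), the first condition confines $(y,z)$ to a set of dimension at most $\sigma+s+|Z|$.

For fixed $(y,z)$, the second condition is a system in $y'$ whose degree-$(d-1)$ part is $(\nabla g)(y',0)$. Homogenising and applying (9) shows that its solution set has dimension at most $\sigma+s$.

Now let $b$ vary over $\mathbb P^{R-1}$. The locus where the Jacobian of $G$ has rank less than $R$ has dimension at most $|Z|+2\sigma+2s+R-1$. Since $2|Y|\ge n-s-1$, its codimension is at least
$$\kappa:=n-2\sigma-R-3>R(R+1)(d-1)2^{d+1}.\tag{20}$$

**The correlation bound.** In (2), put $z'=z+u$. By positivity, we may extend the outer sum to all $z\in[1,P]^Z$ and $|u|\le P$. Expand the square. For fixed $u,w,w'$, the phase is $(\alpha-\beta)\cdot G(y,y',z)$ plus terms of lower degree. Lemma 12 gives
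$$\Gamma_Y(\alpha,\beta)\ll L^nQ^{-\kappa/(2^d(d-1)R)}$$
unless $\alpha-\beta$ lies in a set of measure $O(Q^{R+1}P^{-Rd})$.

By (20), there is $\eta<1/2$ with $\eta\kappa/(2^d(d-1)R)>R+1$. When $Q\asymp P^{Rd/(R+1)}$, the whole torus has measure $O(Q^{R+1}P^{-Rd})$. Summing over dyadic $Q$ therefore gives
$$\sup_\alpha\int_{\mathbb T^R}\Gamma_Y(\alpha,\beta)^\eta\,d\beta\ll P^{-Rd}L^n .$$
The same holds for $\Gamma_Z$. Thus (3) holds with the trivial partition, and Proposition 3 applies.

Finally, suppose that the system is nonsingular. Let $b\ne0$, say $b_1\ne0$. By Euler's identity, every point of $V^*_{b\cdot F}\cap\{F_2=\dots=F_R=0\}$ is a singular zero of the system. This intersection is therefore $\{0\}$, and (9) gives $\sigma\le R-1$. The last assertion of Theorem 2 follows. ∎
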